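\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\ol}{\overline}
\newcommand{\tube}[1]{\mathopen{]}#1\mathclose{[}}
\newcommand{\DR}{\operatorname{DR}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\id}{\mathrm{id}}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
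\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Berthelot's conjecture via tubes of fixed radius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof, within classical rigid geometry, of Berthelot's conjecture that the higher direct images of an overconvergent isocrystal under a smooth proper morphism are overconvergent isocrystals. The conjecture was recently proved by Qin using the arithmetic de Rham stack. We show by one step of Newton's method that relative rigid cohomology can be computed on tubes of a single radius, and then deduce finiteness from the compactness argument of Cartan and Serre. We obtain local freeness and base change on all frames, with no assumption of a Frobenius structure, of projectivity, or of liftability.
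\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Fix a field $k$ of characteristic $p>0$, not necessarily perfect, and a complete discretely valued field $K$ of characteristic $0$ with residue field $k$.

\subsection{Finiteness by compactness}
Cartan and Serre \cite{CS53} proved that coherent cohomology on a compact complex manifold is finite-dimensional by computing it twice. One takes two \v{C}ech complexes, the second obtained by shrinking the open sets of the first. The restriction map is both a quasi-isomorphism and a compact operator, and a theorem of Schwartz \cite{Sch53} gives finiteness. Kiehl \cite{Kie67a} adapted this argument to proper morphisms of rigid spaces. In this paper we apply it to rigid cohomology.

\subsection{Rigid cohomology in families}
Let $f\colon X\to Y$ be a morphism of $k$-varieties and $\cE$ an overconvergent isocrystal on $X$. For every frame $(S,\ol S,\fS)$ over $Y$, relative rigid cohomology gives modules $R^if_{\rig,*}\cE|_{\fS}$ over the sheaf $\cO^\dagger_{\fS}$ of overconvergent functions on the tube of $\ol S$. Berthelot's conjecture \cite[4.3]{Ber86}, in its form with coefficients, predicts that these modules come from an overconvergent isocrystal on $Y$ when $f$ is smooth and proper.

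If $f$ has a proper lift which is smooth around $X$, coherence follows from Kiehl's theorem. In general one has only local embeddings of $X$, and their tubes are not quasi-compact. Such a tube is a union of tubes of radius $\eta<1$. The neighbourhood of $\tube{S}$ above which $\cE$ is defined shrinks as $\eta$ tends to $1$. Rigid cohomology is therefore an inverse limit over $\eta$ of direct limits over neighbourhoods, and Kiehl's argument does not apply to it as it stands.

\subsection{Main results of the paper}

\begin{theorem}[Theorem \ref{main}]\label{intromain}
Let $f\colon X\to Y$ be a smooth proper morphism of separated $k$-schemes of finite type, and let $\cE$ be an overconvergent isocrystal on $X/K$. For every frame $(S,\ol S,\fS)$ over $Y$, the modules $R^if_{\rig,*}\cE|_{\fS}$ are finite locally free over $\cO^\dagger_{\fS}$, and their formation commutes with all morphisms of frames. In particular, for each $i$ they are the realizations of an overconvergent isocrystal on $Y/K$.
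\end{theorem}

The last sentence is \cite[Theorem 6.1.1]{Qin26}, with the same hypotheses. The proof has three steps.
\begin{enumerate}
\item \emph{Smoothness allows us to fix the radius.} One Newton step pushes the tube of radius $\eta$ into a tube of radius about $\eta^2$, and a straight line joins this map to the identity. So the inverse limit over $\eta$ is constant (Theorem \ref{radius}).
\item \emph{Properness allows us to shrink the charts.} The same cohomology is computed whether the affine coordinates are bounded by $1$ or by a number slightly larger than $1$ (Proposition \ref{cech}).
\item \emph{Shrinking both the radius and the charts is a compact operator.} Baire's theorem shows that it is surjective on cohomology above one fixed neighbourhood of $\tube{S}$, and the Cartan--Serre argument applies there (Proposition \ref{finite}).
\end{enumerate}

\begin{remark}
The first step can be seen on a family of plane curves $F(x,y)=0$ which is smooth over $S=\{g\ne0\}$. Smoothness gives $aF_x+bF_y\equiv1 \pmod F$, where $a$ and $b$ are polynomials with powers of $g$ as denominators. The Newton step is
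\[
(x,y)\longmapsto (x,y)-F(x,y)\cdot(a,b),
\]
and it replaces $F$ by a multiple of $F^2$. However badly the family degenerates along $g=0$, this only affects the denominators, whose absolute value is close to $1$ near $\tube{S}$.
\end{remark}

\subsection{Relation to other work}
The liftable case is due to Berthelot \cite[Th\'eor\`eme 5]{Ber86} and Tsuzuki \cite{Tsu03}. Shiho \cite{Shi07} proved versions of the conjecture for a restricted class of frames, using alterations and log crystalline cohomology. His convergent cohomology of radius $\lambda$ is an earlier use of tubes of fixed radius for this problem. Xu \cite{Xu19} treated convergent isocrystals, and Lazda \cite{Laz16} surveys the various forms of the conjecture, including Caro's results for arithmetic $D$-modules. Ertl and Vezzani \cite{EV24} proved the conjecture for constant and motivic coefficients, using motives and solid modules.

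The closest work is that of Qin \cite{Qin26}, who proved the general case. Qin constructs the arithmetic de Rham stack, establishes its six-functor formalism, and compares it with rigid cohomology. The pushforward is then both compact and nuclear, hence perfect. The idea of obtaining finiteness from compactness is common to that proof and ours, and Baire's theorem is also combined with a Schwartz-type lemma, over the field $K$, in \cite[\S6.3]{Qin26}. We use no result of that paper, and we do not reprove its results on the stacks themselves. Qin also reports an independent proof of the conjecture by D'Addezio, through edged crystalline cohomology. We have not seen that proof and cannot compare it with ours.

Our tools are old. Integration along a homotopy goes back, in this subject, to Monsky and Washnitzer \cite{MW68}. Lemma \ref{schwartz} is a variant of the theorems of Schwartz and Kiehl, and Proposition \ref{cech} belongs to the descent formalism of \cite{CT03}. We include proofs of all three. Apart from standard commutative algebra and affinoid geometry, we quote only the facts recalled in Section \ref{recollections}, Nagata's compactification theorem, and Chow's lemma.

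\subsection{Organization of the paper}
Section \ref{recollections} recalls the definitions and the functional analysis that we need. Section \ref{sectionradius} carries out the first step above. Section \ref{sectionfinite} carries out the other two, and proves finiteness and base change above an affinoid. Section \ref{sectionmain} deduces Theorem \ref{intromain}.

\subsection*{Notations and conventions}
We write $K^\circ$ for the ring of integers of $K$ and $\pi$ for a uniformizer. A variety is a separated $k$-scheme of finite type. Formal schemes are separated and topologically of finite type over $K^\circ$, and rigid spaces are those of Tate. All radii belong to $|K^\times|^{\mathbb Q}$. For a tuple $y$ we put $|y|=\max_j|y_j|$. Closures of subschemes are schematic, and a finite module is a finitely generated one.

We compute $R\Gamma$ with functorial flasque resolutions. Given complexes $M_I$ depending functorially on the nonempty subsets $I\subset\{1,\dots,r\}$, we write $\Tot_IM_I$ for the total complex of the ordered \v{C}ech complex $\bigoplus_iM_i\to\bigoplus_{i<j}M_{ij}\to\cdots$.

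\subsection*{AI disclosure}
This paper, including its proofs, was produced by an AI system.

\section{Recollections on rigid cohomology and Fr\'echet modules}\label{recollections}

\subsection{Tubes and isocrystals}
A \emph{frame} $(U,\ol U,P)$ consists of an open immersion of varieties $U\subset\ol U$ and a closed immersion of $\ol U$ into a formal scheme $P$. It is a frame \emph{over} a variety $X$ if a morphism $U\to X$ is given. We put $\cO_P^\dagger=j_U^\dagger\cO_{\tube{\ol U}_P}$. The following facts are in \cite[\S\S1.1, 1.2, 2.1, 2.2]{Ber96} and \cite[Chapters 2--6]{LS07}.

\begin{enumerate}[label=(R\arabic*)]
\item\label{Rtube} The tube $\tube{\ol U}_P$ is the admissible increasing union of the quasi-compact closed tubes $[\ol U]_\eta$, for $|\pi|<\eta<1$. Here $[\ol U]_\eta$ is the locus where the local equations of $\ol U$ in $P$ have absolute value at most $\eta$.

Let $T\subset\tube{\ol U}_P$ be a quasi-compact open subset, and let $\ol U\setminus U$ be cut out by a tuple $h$ of sections of line bundles on $P$. The sets $T_\lambda=T\cap\{|h|\ge\lambda\}$, for $\lambda<1$, are cofinal among the traces on $T$ of the strict neighbourhoods of $\tube{U}_P$, and
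$R\Gamma(T,j_U^\dagger\cF)=\varinjlim_{\lambda\to1}R\Gamma(T_\lambda,\cF)$.

\item\label{Rcoh} The functor $j_U^\dagger$ is exact and the sheaf of rings $\cO_P^\dagger$ is coherent. The category of coherent $\cO_P^\dagger$-modules is the direct limit of the categories of coherent modules on strict neighbourhoods, and likewise with integrable connections. If $P$ is smooth over $K^\circ$, a coherent $\cO^\dagger_P$-module with an integrable connection over $K$ comes from a vector bundle on a strict neighbourhood.

\item\label{Rcover} If $U=\bigcup U_i$ is a finite open cover, and $U_I=\bigcap_{i\in I}U_i$, then $\Tot_Ij^\dagger_{U_I}\cF$ is a resolution of $j^\dagger_U\cF$. If $\ol U=\bigcup\ol U_i$ is an open cover, then the tubes $\tube{\ol U_i}_P$ cover $\tube{\ol U}_P$ admissibly.
\end{enumerate}

\begin{definition}[{\cite[\S8.1]{LS07}}]\label{isoc}
An \emph{overconvergent isocrystal} $\cE$ on $X/K$ consists of a coherent $\cO_P^\dagger$-module $\cE_P$ for every frame $(U,\ol U,P)$ over $X$, and of transitive isomorphisms $u^*\cE_P\cong\cE_{P'}$ for the morphisms $u$ of such frames.
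\end{definition}

This is equivalent to Berthelot's definition \cite[2.3.2]{Ber96}, which is the one used in \cite{Qin26}; see \cite[\S\S7.1, 7.2, 8.1]{LS07}.

Suppose that $P$ is smooth over a formal scheme $\fS$. The two projections of $P\times_\fS P$ give the \emph{Taylor isomorphism} $p_2^*\cE_P\cong p_1^*\cE_P$, which is the identity on the diagonal. It defines an integrable connection on $\cE_P$ relative to $\fS_K$. All the transition isomorphisms between frames smooth over $\fS$ are horizontal, and hence so is the Taylor isomorphism. We write $\DR_P=\cE_P\otimes\Omega^\bullet_{\tube{\ol U}_P/\fS_K}$ for the de Rham complex.

\subsection{Relative rigid cohomology}
The definition of rigid cohomology rests on the following invariance theorem \cite[\S6.5]{LS07}.
\begin{enumerate}[label=(R\arabic*),start=4]
\item\label{Rinv} Let $u\colon(U,\ol U',P')\to(U,\ol U,P)$ be a morphism of frames over $X$ which is the identity on $U$. Suppose that $P'\to P$ and $P\to\fS$ are smooth and that $\ol U'\to\ol U$ is proper. Then $\DR_P\to Ru_*\DR_{P'}$ is a quasi-isomorphism.
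\end{enumerate}

\begin{definition}[{\cite[\S10]{CT03}}]\label{defpush}
Let $f\colon X\to Y$ be a morphism of varieties and $(S,\ol S,\fS)$ a frame over $Y$. Choose a finite open cover $X\times_YS=\bigcup X_i$, and immersions of the $X_i$ into smooth proper formal $\fS$-schemes $P_i$. Embed $X_I=\bigcap_{i\in I}X_i$ diagonally in the product $P_I$ of the $P_i$, $i\in I$, over $\fS$. Let $q_I$ be the projection from the tube of the closure of $X_I$ to $\tube{\ol S}_\fS$. We put
\[
\cK_\fS=Rf_{\rig,*}\cE|_\fS:=\Tot_I Rq_{I,*}\DR_{P_I},\qquad \cH^i_\fS=R^if_{\rig,*}\cE|_\fS:=H^i(\cK_\fS).
\]
\end{definition}

In the derived category of $\cO_\fS^\dagger$-modules, $\cK_\fS$ is independent of the choices \cite[\S10]{CT03}. Pulling the choices back along a morphism of frames $u\colon(S',\ol S',\fS')\to(S,\ol S,\fS)$ gives base change maps $Lu^*\cK_\fS\to\cK_{\fS'}$ and $u^*\cH^i_\fS\to\cH^i_{\fS'}$, which are transitive in $u$.

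\subsection{Fr\'echet modules}
We use two forms of the open mapping theorem \cite[\S8]{Sch02}, and Kiehl's Theorem B \cite{Kie67b}. A null sequence is a sequence tending to $0$.
\begin{enumerate}[label=(F\arabic*)]
\item\label{Fopen} A continuous linear surjection of Fr\'echet spaces over $K$ is open. In particular, null sequences lift to null sequences.
\item\label{Fbaire} If a Fr\'echet space is the union of the images of countably many continuous linear maps from Fr\'echet spaces, then one of these maps is surjective.
\item\label{FB} Coherent sheaves on a quasi-Stein rigid space have no higher cohomology. This applies to an admissible increasing union of a sequence of affinoids, each a Weierstrass domain in the next.
\end{enumerate}

Let $B$ be an affinoid algebra, and let $B_0$ be the image of $K^\circ\langle T\rangle$ under a surjection $K\langle T\rangle\to B$ from a Tate algebra. The ring $B_0$ is noetherian and $\pi$-adically complete. A \emph{Fr\'echet $B$-module} is a Fr\'echet space with a continuous action of $B$. Its open $B_0$-submodules form a basis of neighbourhoods of $0$.

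\begin{definition}
A continuous $B$-linear map $\kappa\colon M\to N$ of Fr\'echet $B$-modules is \emph{compact} if there is an open $B_0$-submodule $M_0\subset M$ whose image in $N/N'$ is finite over $B_0$ for every open $B_0$-submodule $N'\subset N$.
\end{definition}

Since $B_0$ is noetherian, compactness is preserved by composition with continuous $B$-linear maps on either side, and by restriction to closed submodules of the source and the target.

\begin{lemma}[Schwartz, Kiehl]\label{schwartz}
Let $\kappa\colon M\to N$ and $\sigma\colon M'\to N$ be continuous $B$-linear maps of Fr\'echet $B$-modules. Suppose that $\kappa$ is compact and that $\kappa(M)+\sigma(M')=N$. Then $\sigma(M')$ is closed and $N/\sigma(M')$ is finite over $B$.
\end{lemma}
\begin{proof}
Put $L=\kappa(M_0)$. Let $N=N_0\supset N_1\supset\cdots$ be a basis of neighbourhoods of $0$ consisting of open $B_0$-submodules. Each $(L\cap N_j)/(L\cap N_{j+1})$ is finite over $B_0$. Lifting generators, in order of increasing $j$, we get a null sequence $(e_l)_{l\ge1}$ such that every element of $L$ is a sum $\sum c_le_l$ with $c_l\in B_0$. In particular $L$ is bounded.

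By \ref{Fopen} we can write $e_l=\pi\kappa(a_l)+\sigma(b_l)$ with null sequences $(a_l)$ and $(b_l)$. Choose $s$ such that $a_l\in M_0$ for $l>s$. Any $y=\sum c_le_l\in L$ then satisfies
\[
y=\sum_{l\le s}c_le_l+\sigma\Big(\sum_{l>s}c_lb_l\Big)+\pi y',\qquad y'=\kappa\Big(\sum_{l>s}c_la_l\Big)\in L.
\]
Repeat this with $y'$, and so on. The remainders tend to $0$ and the coefficients converge in $B_0$, so $y=\sum_{l\le s}c'_le_l+\sigma(\sum_{l>s}c'_lb_l)$ with $c'_l\in B_0$.

As $L$ spans $\kappa(M)$ over $K$, the map $B^s\oplus M'\to N$ given by $e_1,\dots,e_s$ and $\sigma$ is surjective. This proves finiteness. The map is also open, and the preimage of $\sigma(M')$ is the sum of $M'$ and a submodule of $B^s$. Submodules of $B^s$ are closed, so $\sigma(M')$ is closed.
\end{proof}

\section{Tubes of fixed radius}\label{sectionradius}

In this section we work with one affine piece of $X$ above one affinoid of the base. We show that its cohomology is computed on the tube of any one sufficiently large radius. Properness plays no role here.

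\subsection{Local bases and charts}

\begin{definition}
A \emph{local base} is a frame $(S,\ol S,\fS)$ over $Y$ with $\fS=\Spf\cA$ affine, together with an element $g\in\cA$ such that $S=\ol S\cap\{g\ne0\}$, and an affinoid open subset $W\subset\tube{\ol S}_\fS$. For $n\ge1$ we put
\[
\rho_n=|\pi|^{-1/n},\qquad W_n=W\cap\{|g|\ge\rho_n^{-1}\}=\Sp A_n,\qquad A^\dagger=\varinjlim_nA_n=\Gamma(W,\cO^\dagger_\fS).
\]
A \emph{morphism of local bases} is a morphism $u\colon(S',\ol S',\fS')\to(S,\ol S,\fS)$ of frames over $Y$ such that $u(W')\subset W$ and $u^*g$ divides $g'$. It maps $W'_n$ into $W_n$.
\end{definition}

Fix a local base, and let $\fa\subset\cA$ be the ideal of $\ol S$. By the maximum principle, there is $\eta_0<1$ such that $|a|\le\eta_0$ on $W$ for all $a\in\fa$. All radii called $\eta$, $\eta'$ or $\eta''$ lie strictly between $\eta_0$ and $1$. Products of formal $\fS$-schemes are taken over $\fS$.

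Let $U$ be a variety over $X\times_YS$, immersed in a smooth formal $\fS$-scheme $P$, with closure $\ol U$. We write
\[
R\Gamma_W(U,P):=R\Gamma\big(\tube{\ol U}_P\times_{\fS_K}W,\ \DR_P\big).
\]

\begin{construction}[Charts]
A \emph{chart} is such a variety $U$, together with a closed immersion $U\subset\mathbb A^N_S$ and a finite tuple $\Phi$ of polynomials in $\cA[x]=\cA[x_1,\dots,x_N]$ whose images generate the ideal of $U$. We put $Q=\widehat{\mathbb A}^N_\fS$. We split the coordinates into blocks $x^{(1)},x^{(2)},\dots$, and let $P\supset Q$ be the corresponding product of formal projective spaces over $\fS$. Define
\begin{align*}
D_n&=\{(w,x): w\in W_n,\ |x|\le\rho_n\},\\
V^+(\eta,n)&=D_n\cap\{|\Phi|<\eta\},\\
V(\eta,n)&=D_n\cap\{|\Phi|<\eta,\ |x|\le1\}.
\end{align*}
The last two spaces are quasi-Stein, since they are exhausted by the affinoids on which $|\Phi|\le\xi$, for $\xi<\eta$.
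\end{construction}

Put $R=\cA[1/g][x]$. All our estimates come from the following observation.
\begin{equation}\label{estimate}
\text{For each }G\in R\text{ there is }d\text{ such that }|G|\le\rho_n^d\text{ on }D_n\text{ for all }n\text{, and }\rho_n^d\to1.
\end{equation}

\begin{lemma}\label{interleave}
Let $\ol U$ be the closure of $U$ in $P$, and let $\eta<\eta'$. For $n\gg0$,
\[
V^+(\eta,n)\subset[\ol U]_{\eta'}\cap D_n\qquad\text{and}\qquad[\ol U]_\eta\cap D_n\subset V^+(\eta',n).
\]
The sets $[\ol U]_\eta\cap D_n$ are cofinal among the traces of the strict neighbourhoods of $\tube{U}_P$ on $[\ol U]_\eta\times_{\fS_K}W$. In particular, every strict neighbourhood contains $V^+(\eta,n)$ for $n\gg0$.
\end{lemma}
\begin{proof}
Choose multihomogeneous equations for $\ol U$ in $P$, and dehomogenize them. Inside $D_n$, the tube $[\ol U]_\eta$ is then defined by finitely many inequalities $|G|\le\eta\prod_i\max(1,|x^{(i)}|)^{d_i}$, where the $d_i$ are the degrees of the equation. The product lies between $1$ and a fixed power of $\rho_n$. The polynomials $G$ generate the same ideal of $R$ as $\fa$ and $\Phi$ do, namely the ideal of $U$. Express each set of generators in terms of the other, and apply \eqref{estimate} to the coefficients. This gives the two inclusions.

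The boundary $\ol U\setminus U$ is cut out by the product of $g$ and the equations of the hyperplanes at infinity. The absolute value of this product is $|g|\prod_i\max(1,|x^{(i)}|)^{-1}$, so cofinality follows from \ref{Rtube}.
\end{proof}

Embed $\fS$ in a formal affine space over $K^\circ$. This embeds $P$ in a smooth formal $K^\circ$-scheme. By \ref{Rcoh}, $\cE_P$ therefore comes from a vector bundle with integrable connection on a strict neighbourhood, which we again call $\cE$. By the lemma it is defined on $V^+(\eta,n)$ for $n\gg0$. For an open subset $V$ of this neighbourhood lying above $W$, we put $\DR(V)=\Gamma(V,\cE\otimes\Omega^\bullet_{V/W})$.

\subsection{The Newton homotopy}

\begin{theorem}\label{radius}
Suppose that $U$ is smooth over $S$. For every $\eta$, restriction induces isomorphisms in the derived category
\[
R\Gamma_W(U,P)\cong\varinjlim_n\DR(V^+(\eta,n)),\qquad R\Gamma_W(U,Q)\cong\varinjlim_n\DR(V(\eta,n)).
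\]
\end{theorem}

The essential point is the following lemma.

\begin{lemma}\label{newton}
Suppose that $U$ is smooth over $S$, and let $\eta<\eta'$. For $n\gg0$, the restriction maps
\[
\DR(V^+(\eta',n))\to\DR(V^+(\eta,n))\qquad\text{and}\qquad\DR(V(\eta',n))\to\DR(V(\eta,n))
\]
are homotopy equivalences.
\end{lemma}
\begin{proof}
After subdividing the interval $[\eta,\eta']$, we may assume that $\eta'^2<\eta$. Let $\fb\subset R$ be the ideal generated by $\Phi$, and put $\fc=\fa R+\fb^2$. The surjection of $\cO(S)$-algebras $R/\fc\to\cO(U)$ has square-zero kernel, so it has a section because $U$ is smooth over $S$. Write the image of $x$ under this section as $x+v$, where $v$ is an $N$-tuple of elements of $\fb$. Then $F(x+v)\in\fc$ for every member $F$ of $\Phi$.

Let $t$ be a new variable. By Taylor's formula, $F(x+tv)\equiv F(x)+t\,dF(v)$ modulo $\fb^2[t]$. Setting $t=1$ gives $dF(v)\equiv-F(x)$ modulo $\fc$. Hence
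\[
F(x+tv)\equiv(1-t)F(x)\pmod{\fc[t]}.
\]
Choose $\theta$ and $\eta''$ with $\max(\eta_0,\eta'^2)<\theta<\eta$ and $\eta'<\eta''<1$. By \eqref{estimate}, for $n\gg0$ the following hold on $V^+(\eta',n)\times\{|t|\le\rho_n\}$:
\begin{equation}\label{newtonbound}
|tv|<\eta'',\qquad|\Phi(x+tv)-(1-t)\Phi(x)|\le\theta.
\end{equation}
Define $h(w,x,t)=(w,x+tv)$. By the first inequality, $h$ preserves each of the conditions $|x|\le\rho_n$ and $|x|\le1$. The rest of the proof therefore applies equally to $V^+$ and to $V$, and we write $V_\zeta$ for either $V^+(\zeta,n)$ or $V(\zeta,n)$.

We first pull back the coefficients. Consider the chart given by the diagonal embedding of $U$ in $P\times P$, with coordinates $(x,x')$ and equations $\Phi(x)$ and $x'-x$. The map $(w,x,t)\mapsto(w,x,x+tv)$ lands in the space $V^+(\eta'',n)$ of this chart. By Lemma \ref{interleave}, the Taylor isomorphism is defined there for $n\gg0$. It gives a horizontal isomorphism $h^*\cE\cong\mathrm{pr}^*\cE$ which is the identity at $t=0$.

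Now let $\zeta\in\{\eta,\eta'\}$ and $\xi<\zeta$. Choose $s$ with $1<s\le\rho_n$ and $s\xi<\zeta$. By \eqref{newtonbound}, $h$ maps $(V_\zeta\cap\{|\Phi|\le\xi\})\times\{|t|\le s\}$ into $V_\zeta$. For $\omega\in\DR(V_\zeta)$ we can therefore expand
\[
h^*\omega=\sum_{m\ge0}(\alpha_m+dt\wedge\beta_m)\,t^m,\qquad\alpha_m,\beta_m\in\DR(V_\zeta),
\]
and the coefficients decay geometrically on each affinoid $V_\zeta\cap\{|\Phi|\le\xi\}$. Since $|m+1|^{-1}$ grows at most polynomially, the series $\Lambda\omega=\sum_m\beta_m/(m+1)$ converges in $\DR(V_\zeta)$. Comparing coefficients gives
\[
d\Lambda\omega+\Lambda d\omega=\sum_{m\ge1}\alpha_m=h_1^*\omega-\omega,
\]
where $h_1$ is the restriction of $h$ to $t=1$. So $h_1^*$ is homotopic to the identity on both $\DR(V_\eta)$ and $\DR(V_{\eta'})$.

Finally, $h_1$ maps $V_{\eta'}$ into $V_\eta$, by \eqref{newtonbound} and because $\theta<\eta$. Thus $h_1^*\colon\DR(V_\eta)\to\DR(V_{\eta'})$ is a homotopy inverse to restriction.
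\end{proof}

\begin{proof}[Proof of Theorem \ref{radius}]
By \ref{Rtube}, Lemma \ref{interleave} and \ref{FB}, we have
\[
R\Gamma_W(U,P)\cong R\varprojlim_\eta\varinjlim_nR\Gamma\big([\ol U]_\eta\cap D_n,\cE\otimes\Omega^\bullet\big)\cong R\varprojlim_\eta\varinjlim_n\DR(V^+(\eta,n)).
\]
The second isomorphism holds because the two towers in $\eta$ are interleaved. By Lemma \ref{newton}, the transition maps of the last tower are quasi-isomorphisms, so its derived limit is isomorphic to each of its terms. The closure of $U$ in $Q$ is $\ol U\cap Q$, and intersecting every space above with $\{|x|\le1\}$ proves the second statement.
\end{proof}

\section{Finiteness and base change}\label{sectionfinite}

From now on $f\colon X\to Y$ is smooth and proper. In this section we prove Berthelot's conjecture in a local form.

\subsection{Two \v{C}ech complexes}

\begin{theorem}\label{local}
For every local base, $R\Gamma(W,\cK_\fS)$ is a perfect complex of $A^\dagger$-modules. For every morphism of local bases, the base change map
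\[
R\Gamma(W,\cK_\fS)\otimes^L_{A^\dagger}A'^\dagger\longrightarrow R\Gamma(W',\cK_{\fS'})
\]
is an isomorphism.
\end{theorem}

\begin{construction}\label{cover}
Fix a local base, and write $X$ for $X\times_YS$. By Nagata's theorem \cite{Con07}, $X$ is a schematically dense open subscheme of a proper $\ol S$-scheme $\ol X$. Since $X$ is proper over $S$, we have $X=\ol X\times_{\ol S}S$. Only this equality and the properness of $\ol X$ over $\ol S$ are used below.

Choose an affine open cover $\ol X=\ol X_1\cup\dots\cup\ol X_r$ and closed immersions of the $\ol X_i$ into $Q_i=\widehat{\mathbb A}^{N_i}_\fS$. Put $P_i=\widehat{\mathbb P}^{N_i}_\fS$. For nonempty $I\subset\{1,\dots,r\}$, put
\[
\ol X_I=\bigcap_{i\in I}\ol X_i,\qquad X_I=X\cap\ol X_I,\qquad Q_I=\prod_{i\in I}Q_i,\qquad P_I=\prod_{i\in I}P_i.
\]
As $\ol X$ is separated, $\ol X_I$ is closed in $Q_I$. Choose tuples $\Phi_I$ of polynomials over $\cA$ whose images generate its ideal in the affine space over $\ol S$, in such a way that $\Phi_I$ contains $\Phi_J$ whenever $J\subset I$. Each $X_I$ is now a chart, smooth over $S$. We denote its tubes by $V_I^+(\eta,n)$ and $V_I(\eta,n)$. For $J\subset I$, the projection maps them to $V_J^+(\eta,n)$ and $V_J(\eta,n)$ respectively.
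\end{construction}

By definition, $R\Gamma(W,\cK_\fS)=\Tot_IR\Gamma_W(X_I,P_I)$. Properness enters through the next proposition. It says that rigid cohomology may be computed with a cover of $\ol X$ as well as with a cover of $X$.

\begin{proposition}\label{cech}
The restriction map $\Tot_IR\Gamma_W(X_I,P_I)\to\Tot_IR\Gamma_W(X_I,Q_I)$ is a quasi-isomorphism.
\end{proposition}
\begin{proof}
For subsets $I$ and $J$, not both empty, put $M_{I,J}=R\Gamma_W(X_{I\cup J},P_I\times Q_J)$. The projections make this functorial in $I$ and $J$. We compare both sides with $\Tot_{I,J}M_{I,J}$, where $I$ and $J$ are nonempty.

\emph{(a) For $J\ne\emptyset$, the map $M_{\emptyset,J}\to\Tot_IM_{I,J}$ is a quasi-isomorphism.}
Since $P_I$ is smooth and proper over $\fS$, \ref{Rinv} identifies $M_{I,J}$ with the cohomology above $W$ of $j^\dagger_{X_{I\cup J}}\DR_{Q_J}$, on the tube of the closure of $X_J$ in $Q_J$. Apply \ref{Rcover} to the cover of $X_J$ by the $X_J\cap X_i$.

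\emph{(b) For $I\ne\emptyset$, the map $M_{I,\emptyset}\to\Tot_JM_{I,J}$ is a quasi-isomorphism.}
Let $\ol U$ be the closure of $X_I$ in $P_I$. The closure of $X_I$ in $\ol U\times_{\ol S}\ol X$ is proper over $\ol U$, and is an isomorphism over $X_I$. By Chow's lemma in the form \cite[I, 5.7.12]{RG71}, it is dominated by a blow-up $Z\to\ol U$ with centre outside $X_I$. So $X_I$ is schematically dense in $Z$, and its inclusion in $\ol X$ extends to an $\ol S$-morphism $\phi\colon Z\to\ol X$.

Embed $Z$ as a closed subscheme of some $P'=\widehat{\mathbb P}^N_\fS\times P_I$. Put $Z_J=\phi^{-1}(\ol X_J)$, with $Z_\emptyset=Z$, and let $P'_J\subset P'$ be the complement of $Z\setminus Z_J$. The closure of $X_{I\cup J}$ in $P'_J\times Q_J$ is the graph of $\phi|_{Z_J}$. This graph is closed even in $P'\times Q_J$, because the graph of $\phi$ is closed in $Z\times_{\ol S}\ol X$. It is therefore proper over $P_I\times Q_J$, and it projects isomorphically to $Z_J\subset P'_J$. So \ref{Rinv} gives quasi-isomorphisms
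\[
M_{I,J}\longrightarrow R\Gamma_W(X_{I\cup J},P'_J\times Q_J)\longleftarrow R\Gamma_W(X_{I\cup J},P'_J),
\]
functorial in $J$, including $J=\emptyset$. The right-hand term is the cohomology of the single complex $\DR_{P'}$ of the frame $(X_I,Z,P')$ on the part of $\tube{Z_J}_{P'}$ above $W$. Apply \ref{Rcover} to the cover of $Z$ by the $Z_j$.

By (a) and (b), the augmentations
\[
\Tot_IM_{I,\emptyset}\xrightarrow{\ \epsilon_1\ }\Tot_{I,J}M_{I,J}\xleftarrow{\ \epsilon_2\ }\Tot_JM_{\emptyset,J}
\]
are quasi-isomorphisms. For $I\cup J\subset L$, the natural maps $Q_L\to P_I\times Q_J$ induce compatible maps $M_{I,J}\to M_{\emptyset,L}$. Hence the usual formula for the cup product,
\[
(\delta c)_{l_0<\dots<l_q}=\sum_{a=0}^qc_{\{l_0,\dots,l_a\},\{l_a,\dots,l_q\}},
\]
defines a map of complexes $\delta\colon\Tot_{I,J}M_{I,J}\to\Tot_LM_{\emptyset,L}$. We have $\delta\epsilon_2=\id$, so $\delta$ is a quasi-isomorphism. The restriction map in the statement is $\delta\epsilon_1$.
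\end{proof}

Fix radii $\eta<\eta'$. For $n\gg0$ the bundles $\cE$ on the various charts, and the finitely many isomorphisms and compatibilities between them, are defined on all the $V_I^+(\eta',n)$. We put
\[
C_n^+=\Tot_I\DR(V_I^+(\eta',n)),\qquad C_n=\Tot_I\DR(V_I(\eta,n)).
\]
These are complexes of Fr\'echet $A_n$-modules with continuous $A_n$-linear differentials, concentrated in a bounded range of degrees independent of $n$. Theorem \ref{radius} and Proposition \ref{cech} give
\begin{equation}\label{comparison}
R\Gamma(W,\cK_\fS)\cong\varinjlim_nC_n^+\xrightarrow{\ \sim\ }\varinjlim_nC_n,
\end{equation}
where the arrow is restriction and is a quasi-isomorphism.

\subsection{Finiteness}

\begin{proposition}\label{finite}
For all $n\gg0$ and all $i$, the $A_n$-module $H^i(C_n)$ is finite, and $dC_n^{i-1}$ is closed in $C_n^i$.
\end{proposition}

We need two lemmas. For an affinoid $A_n$-algebra $B$, let $C_B$ be the complex formed in the same way as $C_n$ from the spaces $V_I(\eta,n)\times_{W_n}\Sp B$ and their de Rham complexes relative to $\Sp B$. Thus $C_{A_m}=C_m$ for $m\ge n$. For a Fr\'echet module $M$ and variables $t=(t_1,\dots,t_s)$, let $M\langle t\rangle$ be the module of power series whose coefficients tend to $0$ in $M$.

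\begin{lemma}\label{terms}
The terms of $C_B$ are flat over $B$. We have $C_{B\langle t\rangle}=C_B\langle t\rangle$, and $C_{B/\fb}=C_B/\fb C_B$ for every ideal $\fb\subset B$.
\end{lemma}
\begin{proof}
Each term is a finite sum of modules $\Gamma(V,\cF)$, where $\cF$ is a vector bundle on a quasi-Stein space $V$ which is flat over $B$. By \ref{FB}, the functor $M\mapsto\Gamma(V,\cF\otimes_BM)$ is exact on finite $B$-modules. Taking a finite presentation of $M$, we see that it equals $\Gamma(V,\cF)\otimes_BM$. This proves flatness and the last assertion. The assertion about $B\langle t\rangle$ holds on each affinoid of an exhaustion of $V$, and hence in the limit.
\end{proof}

\begin{lemma}\label{compact}
In each degree, the restriction map $C_n^+\to C_n$ is compact over $A_n$.
\end{lemma}
\begin{proof}
Choose $\xi$ with $\eta<\xi<\eta'$. Restriction of a coherent sheaf $\cF$ from $V_I^+(\eta',n)$ to $V_I(\eta,n)$ factors through restriction between the affinoids
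\[
V'=D_n\cap\{|\Phi_I|\le\xi\}\quad\supset\quad V''=D_n\cap\{|\Phi_I|\le\eta,\ |x|\le1\}.
\]
Choose finitely many generators $e_l$ of $\cF(V')$. The algebra $\cO(V')$ is a quotient of $A_n\langle x/\rho_n,y/\xi\rangle$, through $y\mapsto\Phi_I$. So the sums $\sum a_{\alpha\beta l}\,x^\alpha\Phi_I^\beta e_l$, in which the numbers $\|a_{\alpha\beta l}\|\rho_n^{|\alpha|}\xi^{|\beta|}$ are at most $1$ and tend to $0$, form an open $(A_n)_0$-submodule of $\cF(V')$. Here $\|\cdot\|$ is the residue norm with unit ball $(A_n)_0$, and $|\alpha|$, $|\beta|$ are total degrees.

On $V''$, the term of index $(\alpha,\beta,l)$ has norm at most a constant times $\rho_n^{-|\alpha|}(\eta/\xi)^{|\beta|}$, and this bound tends to $0$. Modulo a given open submodule of $\cF(V'')$, only a fixed finite set of terms survives, and their coefficients are bounded. Thus $\cF(V')\to\cF(V'')$ is compact.
\end{proof}

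\begin{proof}[Proof of Proposition \ref{finite}]
We use descending induction on $i$. The statement is trivial for large $i$. Assume it in degree $i+1$, and fix $n$ such that $dC^i_n$ is closed. Write $Z_m$ and $Z_m^+$ for the cocycles of degree $i$ in $C_m$ and $C_m^+$.

\emph{Step 1. For $m\ge n$, the map $Z_n\langle t\rangle\to Z_m$ sending $t$ to $\pi/g^m$ is surjective.}
We have $A_m=A_n\langle t\rangle/(\pi-g^mt)$, so $C_m=C_n\langle t\rangle/(\pi-g^mt)$ by Lemma \ref{terms}. Lift $z\in Z_m$ to $c=\sum c_lt^l\in C_n^i\langle t\rangle$. Then $dc=(\pi-g^mt)b$ for some $b=\sum b_lt^l\in C_n^{i+1}\langle t\rangle$. That is,
\[
\pi b_l=dc_l+g^mb_{l-1}\qquad(l\ge0,\ b_{-1}=0).
\]
By induction on $l$, every $b_l$ lies in $dC_n^i$. This is a Fr\'echet space, so \ref{Fopen} gives $b=da$ with $a\in C_n^i\langle t\rangle$. Then $c-(\pi-g^mt)a$ is a cocycle lifting $z$.

\emph{Step 2. For $m\gg0$, the map $Z_m^+\oplus C_m^{i-1}\to Z_m$ sending $(z^+,c)$ to $z^++dc$ is surjective.}
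For $m\ge n$, consider the Fr\'echet space
\[
G_m=\{(z,z^+,c)\in Z_n\times Z_m^+\times C_m^{i-1}\ :\ z=z^++dc\text{ in }C_m^i\}.
\]
The images of the projections $G_m\to Z_n$ increase with $m$, and their union is $Z_n$ by \eqref{comparison}. By \ref{Fbaire}, $G_m\to Z_n$ is surjective for all $m\gg0$.

Take such an $m$, and let $z\in Z_m$. By Step 1, $z=\sum_l(\pi/g^m)^lz_l$ for a null sequence $(z_l)$ in $Z_n$. Lift it to a null sequence $(z_l,z_l^+,c_l)$ in $G_m$. Since $\pi/g^m$ is power-bounded in $A_m$, the series $z^+=\sum_l(\pi/g^m)^lz_l^+$ and $c=\sum_l(\pi/g^m)^lc_l$ converge, and $z=z^++dc$.

\emph{Step 3.} By Lemma \ref{compact}, the map $Z_m^+\to Z_m$ is compact over $A_m$. By Step 2, Lemma \ref{schwartz} applies to this map and to $d\colon C_m^{i-1}\to Z_m$. It gives the statement in degree $i$ for all $m\gg0$.
\end{proof}

\subsection{Base change}

\begin{proposition}\label{basechange}
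For $n\gg0$, the complex $C_n$ is perfect over $A_n$, and $C_n\otimes^L_{A_n}B\to C_B$ is an isomorphism in the derived category for every affinoid $A_n$-algebra $B$.
\end{proposition}
\begin{proof}
Take $n$ as in Proposition \ref{finite}. Then $C_n$ is a bounded complex of flat modules with finite cohomology over a noetherian ring, so it is perfect.

Write $B=A_n\langle t\rangle/\fb$ with $t=(t_1,\dots,t_s)$. The differentials of $C_n$ have closed images, so \ref{Fopen} gives
\[
H^i(C_n\langle t\rangle)=H^i(C_n)\langle t\rangle=H^i(C_n)\otimes_{A_n}A_n\langle t\rangle.
\]
The second equality holds because $H^i(C_n)$ is finite. As $A_n\langle t\rangle$ is flat over $A_n$, the map $C_n\otimes_{A_n}A_n\langle t\rangle\to C_n\langle t\rangle$ is a quasi-isomorphism. By Lemma \ref{terms}, both sides are bounded complexes of flat $A_n\langle t\rangle$-modules. The map therefore remains a quasi-isomorphism modulo $\fb$, where it becomes $C_n\otimes_{A_n}B\to C_B$.
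\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Take $n$ as in Proposition \ref{basechange}. By \eqref{comparison},
\[
R\Gamma(W,\cK_\fS)\cong\varinjlim_mC_{A_m}\cong C_n\otimes^L_{A_n}A^\dagger,
\]
and this complex is perfect.

Given a morphism of local bases, pull back $\ol X$, its cover, the embeddings and the equations $\Phi_I$ to $\fS'$. Choose $\eta$ larger than the constant $\eta_0$ of each base, and then choose $n$. The tubes $V_I(\eta,m)$ and the bundles $\cE$ for the second base are the pullbacks of those for the first, for $m\gg0$. So \eqref{comparison} and Proposition \ref{basechange} give
\[
R\Gamma(W',\cK_{\fS'})\cong\varinjlim_mC_{A'_m}\cong C_n\otimes^L_{A_n}A'^\dagger.
\]
All these identifications are induced by pullback of forms, so they are compatible with the base change map.
\end{proof}

\section{Berthelot's conjecture}\label{sectionmain}

\subsection{Proof of the main theorem}
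It remains to globalize Theorem \ref{local} and to pass from complexes to their cohomology sheaves.

\begin{theorem}\label{main}
Let $f\colon X\to Y$ be a smooth proper morphism of varieties, let $\cE$ be an overconvergent isocrystal on $X/K$, and let $i\ge0$.
\begin{enumerate}
\item For every frame $(S,\ol S,\fS)$ over $Y$, the $\cO_\fS^\dagger$-module $\cH^i_\fS=R^if_{\rig,*}\cE|_\fS$ is finite locally free.
\item For every morphism $u\colon(S',\ol S',\fS')\to(S,\ol S,\fS)$ of frames over $Y$, the map $u^*\cH^i_\fS\to\cH^i_{\fS'}$ is an isomorphism.
\end{enumerate}
Hence the modules $\cH^i_\fS$ are the realizations of an overconvergent isocrystal on $Y/K$.
\end{theorem}
\begin{proof}
\emph{Reduction to local bases.} The assertions are local on the tubes, so we may assume that $\fS=\Spf\cA$ and $\fS'$ are affine. Write $S=\ol S\cap\bigcup_{a\ge1}\{g_a\ne0\}$ with finitely many $g_a\in\cA$, and put $g_0=\pi$. The rational domains $\{|g_b|\le|g_a|\text{ for all }b\}$, indexed by $a\ge0$, cover $\fS_K$ admissibly.

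Let $(U,\ol U,P)$ be a frame mapping to $(S,\ol S,\fS)$. Above the $a$-th domain, $U$ and $U\cap\{g_a\ne0\}$ have the same tube, and they have the same functor $j^\dagger$ by \ref{Rtube}. On that domain, replacing $S$ by $\ol S\cap\{g_a\ne0\}$ therefore changes neither $\cO_\fS^\dagger$ nor $\cK_\fS$. So $\tube{\ol S}_\fS$ is admissibly covered by affinoids $W$ on which we may assume that we have a local base.

Likewise, $\tube{\ol S'}_{\fS'}$ is admissibly covered by such affinoids $W'$, each mapping into some $W$. Since $|u^*g|=1$ on $\tube{S'}_{\fS'}\cap W'$, we may replace $g'$ by $g'u^*g$ in the same way. Thus $u$ is locally a morphism of local bases.

\emph{Coherence and derived base change.} Apply Theorem \ref{local} to the inclusions of the affinoid subdomains of $W$. It shows that
\[
R\Gamma(W,\cK_\fS)\otimes^L_{A^\dagger}\cO_\fS^\dagger|_W\longrightarrow\cK_\fS|_W
\]
is an isomorphism. So $\cK_\fS$ is a perfect complex, and the $\cH^i_\fS$ are coherent by \ref{Rcoh}. Applying Theorem \ref{local} to $u$, we then get
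\begin{equation}\label{derived}
Lu^*\cK_\fS\xrightarrow{\ \sim\ }\cK_{\fS'}.
\end{equation}

\emph{Local freeness and base change.} Embed $\fS$ as a closed formal subscheme of $\fT=\widehat{\mathbb A}^N_{K^\circ}$. Consider the frames $(S,\ol S,\fT^m)$ for $m=1,2,3$, with the diagonal embeddings. The projections between them are flat and $j^\dagger$ is exact, so pullback along these projections is exact. Hence \eqref{derived} gives isomorphisms
\[
p_2^*\cH^i_\fT\cong\cH^i_{\fT^2}\cong p_1^*\cH^i_\fT.
\]
By transitivity of the base change maps, their composite is the identity on the diagonal and satisfies the cocycle condition on $\fT^3$. It therefore defines an integrable connection on the coherent module $\cH^i_\fT$, which is locally free by \ref{Rcoh}.

For a bounded complex whose cohomology sheaves are all locally free, derived pullback commutes with taking cohomology. So \eqref{derived}, applied to $\fS\to\fT$, shows that $\cH^i_\fS$ is the pullback of $\cH^i_\fT$. This proves (1). Now $\cK_\fS$ also has locally free cohomology sheaves, and \eqref{derived} gives (2).

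By (1), (2) and transitivity, the modules $\cH^i_\fS$ satisfy Definition \ref{isoc}.
\end{proof}

\begin{remark}
To read the result in Berthelot's definition of an overconvergent isocrystal, take proper smooth frames for the members of an open cover of $Y$. Part (2), applied to the projections from the products of these frames, gives the overconvergent stratifications and the gluing isomorphisms. This is the form in which the conjecture is stated in \cite[Theorem 6.1.1]{Qin26}.
\end{remark}

\end{document}
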